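\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SL}{\mathrm{SL}(2,\R)}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\HS}{\mathrm{HS}}
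\newcommand{\Xs}{\Xi_{\mathrm{sing}}}
\newcommand{\Xr}{\Xi_{\mathrm{reg}}}
\DeclareMathOperator{\Dev}{Dev}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{The deviation spectrum of Heisenberg translation flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the growth of ergodic integrals for the lifts of translation flows to prequantum circle bundles. For a typical line bundle of degree $N$ over a typical surface of genus $g$, the cohomological equation has exactly $N+g-1$ obstructions, as many as there are holomorphic wave functions. Each obstruction produces ergodic integrals that grow like a positive power of time, and we compute the sum of these exponents in closed form. On every translation surface, in almost every direction, all of the lifted flows equidistribute with a power saving. This answers a question of Arana-Herrera, Athreya, and Forni. The proofs use a version of the Kontsevich--Zorich cocycle that preserves a Hermitian form of signature $(N+g-1,\infty)$.
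\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation.}
The slow equidistribution of a parabolic flow is described by its \emph{deviation spectrum}. This is a list of invariant distributions, each paired with the power of time that it contributes to ergodic integrals. For translation flows, Zorich \cite{Z} and Kontsevich \cite{K} discovered, and Forni \cite{F02} proved, that these powers are the positive Lyapunov exponents of the Kontsevich--Zorich cocycle. Their sum was computed by Eskin, Kontsevich, and Zorich \cite{EKZ}. For Heisenberg nilflows, Flaminio and Forni \cite{FlF} showed that every infinite dimensional irreducible component carries one invariant distribution, whose exponent is typically $1/2$.\\

\paragraph*{\bf Heisenberg translation flows} Arana-Herrera, Athreya, and Forni \cite{AAF} introduced a class of flows that combines these two examples. One takes a circle bundle over a translation surface, with a connection whose curvature is a non-zero multiple of the area form, and lifts a translation flow by parallel transport. They asked whether ergodic averages converge at polynomial speed for generic parameters \cite[Question 3.10]{AAF}. In this paper we answer that question and find the whole deviation spectrum.

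Neither of the two known methods applies as it stands. The Heisenberg relations hold for the vector fields, but the cone points prevent them from integrating to a group action. The twisted cocycles of Bufetov and Solomyak \cite{BS} and Forni \cite{F22} require a flat bundle, and in the presence of curvature the twisted de Rham differential does not square to zero.\\

\paragraph*{\bf Main results} We prove the following.
\begin{enumerate}
\item \textit{Deviation spectrum:} A line bundle of degree $N$ over a surface of genus $g$ has exactly $N+g-1$ deviation exponents, all positive. The corresponding distributions are the only obstructions to the cohomological equation; see Theorem \ref{thm:dev}.
\item \textit{Sum formula:} The exponents add up to $N/2$ plus an explicit contribution from the cone points; see Theorem \ref{thm:sum}.
\item \textit{Speed of ergodicity:} On every surface, in almost every direction, every lift equidistributes with a power saving. Generic observables with zero fiber averages typically have exponent exactly $1/2$; see Theorem \ref{thm:every} and Corollary \ref{cor:sharp}.
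\end{enumerate}

\subsection{The deviation spectrum.}
Let $(M,\omega)$ be a translation surface of area one and genus $g\geq1$. Let $\Sigma$ be the zero set of $\omega$, or a marked point if $g=1$, and let $2\pi k_o$ be the cone angle at $o\in\Sigma$. Let $L$ be a Heisenberg line bundle of degree $N\geq1$; see \S\ref{sec:conv}. We write $X$ and $Y$ for the vertical and horizontal covariant derivatives, $U_t=e^{tX}$ for the vertical parallel transport of sections, and
\[
I_Tf:=\int_0^TU_tf\,dt,\qquad \Dev_T(f):=\sup|I_{T'}f(\bx)|.
\]
The supremum is over all $0\le T'\le T$ and all $\bx\in M$ whose orbit avoids $\Sigma$ up to time $T'$. Our observables form the space $\cF$ of sections that are $C^1$ on $M\setminus\Sigma$ and satisfy
\[
\|f\|_{\cF}:=\|f\|_{L^\infty}+\|Yf\|_{L^2}<\infty.
\]
It contains every smooth section over $M$. The group $\SL$ acts on the moduli space $\cP_N$ of triples $S=(M,\omega,L)$ with $(M,\omega)$ in a fixed stratum. Set
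\[
r:=N+g-1.
\]

\begin{theorem}\label{thm:dev}
Let $\nu$ be an ergodic $\SL$-invariant probability measure on $\cP_N$. There are numbers
\[
1>\lambda_1\geq\dots\geq\lambda_r>0
\]
with the following property. For $\nu$-almost every $S$ there are continuous linear functionals $\cD_1,\dots,\cD_r$ on $\cF$, which restrict to linearly independent $X$-invariant distributions on $M\setminus\Sigma$, such that for every $f\in\cF$:
\begin{enumerate}
\item If $\cD_1(f)=\dots=\cD_{i-1}(f)=0$ and $\cD_i(f)\neq0$, then
\[
\lim_{T\to\infty}\frac{\log\Dev_T(f)}{\log T}=\lambda_i.
\]
\item The equation $Xu=f$ has a solution $u\in L^2$ if and only if $\cD_i(f)=0$ for all $i$. In this case $\Dev_T(f)=O(T^\epsilon)$ for every $\epsilon>0$.
\end{enumerate}
\end{theorem}

The number $r$ is the dimension of the space of square-integrable holomorphic sections of $L$ over $M\setminus\Sigma$. Thus the obstructions for the prequantized flow are counted by its quantization. In contrast with the classical Kontsevich--Zorich spectrum, no invariant measure has a vanishing $\lambda_i$.

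\subsection{The sum of the exponents.}
A \emph{twist} of $L$ is obtained by adding $2\pi i(\xi_1\operatorname{Re}\omega+\xi_2\operatorname{Im}\omega)$ to the connection, with $\xi\in\R^2$. Twisting by a multiple of $\operatorname{Im}\omega$ amounts to adding a constant rotation of the fibers to the vertical flow. Set
\[
\kappa:=\frac1{12}\sum_{o\in\Sigma}\Big(k_o-\frac1{k_o}\Big).
\]

\begin{theorem}\label{thm:sum}
If the measure $\nu$ of Theorem \ref{thm:dev} is invariant under twists, then $\lambda_1\le1/2$ and
\[
\lambda_1+\dots+\lambda_{N+g-1}=\frac N2+\kappa.
\]
\end{theorem}

The theorem applies to almost every bundle over almost every surface, with respect to any $\SL$-invariant probability measure on a stratum; see Remark \ref{rem:measures}. For $g=1$ it gives the exponent $1/2$ of \cite{FlF} with multiplicity $N$. In genus two and degree one the two exponents add up to $13/18$ or $3/4$, according to the stratum. In general $\kappa\le(g-1)/4$, so
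\begin{equation}\label{eq:deficit}
\sum_{i=1}^r\Big(\frac12-\lambda_i\Big)=\frac{g-1}2-\kappa\geq\frac{g-1}4 .
\end{equation}
Hence in higher genus exponents strictly between $0$ and $1/2$ occur in every degree, while their total distance from $1/2$ does not depend on the degree.

\subsection{Speed of ergodicity.}
Let $C\to M$ be a Heisenberg circle bundle, $\mu$ its natural probability measure, and $\widehat R$ the generator of the circle action. Given a direction on $M$, let $\widehat W$ be the parallel lift of the unit vector field in that direction, and let $\Phi^c$ be the flow of $\widehat W+c\widehat R$. For a function $F$ on $C$, define $\Dev^c_T(F)$ as above, using the flow $\Phi^c$.

\begin{theorem}\label{thm:every}
For every translation surface there are $\delta>0$ and a set of directions of full measure such that, in each of these directions and for every Heisenberg circle bundle $C$:
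\begin{enumerate}
\item There is $K>0$ such that for all $c\in\R$, all $F\in C^3(C)$, all $T\geq1$, and all $\bx\in C$ with infinite forward orbit,
\[
\bigg|\int_0^TF(\Phi^c_t\bx)\,dt-T\int_CF\,d\mu\bigg|\le K\|F\|_{C^3}T^{1-\delta}.
\]
\item For almost every $c$, every $F\in C^\infty(C)$ with zero fiber averages satisfies $\Dev_T^c(F)=O(T^{1/2+\epsilon})$ for all $\epsilon>0$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:sharp}
Let $\nu$ be as in Theorem \ref{thm:sum}. For $\nu$-almost every $S$ and almost every $c$, the vertical flow on the circle bundle of $L$ satisfies
\[
\lim_{T\to\infty}\frac{\log\Dev^c_T(F)}{\log T}=\frac12
\]
for all smooth $F$ with zero fiber averages outside a countable union of closed hyperplanes.
\end{corollary}

\paragraph*{\bf Earlier work} We follow the Hodge theoretic strategy of \cite{K,F02}, in the form given by Forni, Matheus, and Zorich \cite{FMZ}. The operator $Z$ of \S\ref{sec:CR} is modeled on the partial isometry of \cite{F97}, and the use of a third component in \S\ref{sec:hodge} is reminiscent of Rumin's complex \cite{R}. For functions on the base, Theorem \ref{thm:every}(1) is due to Athreya and Forni \cite{AF}, and we quote their result. Computing a curvature through determinants goes back to Quillen \cite{Q} and is the method of \cite{EKZ}, where $\kappa$ also appears. The curvature of bundles of holomorphic wave functions has been studied as the viscosity of quantum Hall states \cite{ASZ,KMMW}, including on surfaces with cone points \cite{CW}.\\

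\paragraph*{\bf Decay of correlations} Theorem 3.7 of \cite{AAF} asserts that correlations of smooth observables with zero fiber averages decay faster than any power. Its proof differentiates a transported observable in the transverse direction. In higher genus that observable jumps across separatrices, and the proof does not account for the jumps. Remark \ref{rem:corr} shows that the asserted estimate fails. From \cite{AAF} we use only the definitions, the classification of the bundles, and the wave transform.\\

\paragraph*{\bf Organization} In \S\ref{sec:hol} we fix conventions and prove an estimate on holomorphic wave functions. In \S\ref{sec:hodge} we construct the cocycle. In \S\ref{sec:erg} we relate it to ergodic integrals and prove Theorem \ref{thm:every}. Theorem \ref{thm:dev} is proved in \S\ref{sec:lyap}, and Theorem \ref{thm:sum} and Corollary \ref{cor:sharp} in \S\ref{sec:sum}.

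\section{Holomorphic wave functions}\label{sec:hol}

We first describe the Cauchy--Riemann operators of a Heisenberg line bundle. The estimate at the end of this section is the source of both the power saving and the positivity of the exponents.

\subsection{Conventions.}\label{sec:conv}
In flat coordinates write $\omega=dx+i\,dy$ and $\eta=dx\wedge dy$. A \emph{Heisenberg line bundle} of degree $N$ is a Hermitian line bundle over $M$ with a unitary connection of curvature $-ib\eta$, where
\[
b:=2\pi N .
\]
Complex conjugation reduces negative degrees to positive ones. Around every point, including the points of $\Sigma$, there is a \emph{radial frame}, in which the connection is $d-\frac{ib}2(x\,dy-y\,dx)$. This expression is $\SL$-invariant, so $\SL$ acts on $\cP_N$ by changing $\omega$ and keeping the bundle and its connection. We write $g_t=\operatorname{diag}(e^t,e^{-t})$. On $g_tS$ the operators $X$ and $Y$ become $e^tX$ and $e^{-t}Y$.

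We let $\sigma=\sigma(S)$ be the minimum of $1$ and the length of the shortest saddle connection. Inner products are linear in the first variable, and $\|\cdot\|$ applied to a section is the $L^2$ norm. When discussing cocycles we pass to a finite cover of the stratum on which the surfaces have no automorphisms. The remaining automorphisms are unit scalars, which affect neither norms nor subspaces.

\begin{remark}\label{rem:measures}
The fibers of $\cP_N$ over the stratum are torsors under $H^1(M;\R/\Z)$ \cite[Theorem 2.7]{AAF}. Extend an $\SL$-invariant probability measure on the stratum by Haar measure on the fibers. The result is invariant under the group $\SL\ltimes\R^2$ generated by $\SL$ and the twists. By Mautner's phenomenon its ergodic components for this group are ergodic for $g_1$, so Theorems \ref{thm:dev} and \ref{thm:sum} apply to them. Over a Masur--Veech measure there is only one component. Indeed, almost surely no non-zero integral homology class has zero period, and then the twists act ergodically on the fiber.
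\end{remark}

\paragraph*{\bf Fourier modes} The wave transform \cite[\S6.2]{AAF} identifies the Fourier components $F_n$ of a function $F$ on the circle bundle with sections of the powers of $L$. On $F_n$ the flow of $\widehat X+c\widehat R$ acts by $e^{2\pi inct}U_t$. This is vertical parallel transport for a twist by a multiple of $dy$, and such a twist does not change $Y$.

\subsection{Cauchy--Riemann operators.}\label{sec:CR}
Let $W$ be the space of $u\in L^2$ whose distributional derivatives $Xu$ and $Yu$ on $M\setminus\Sigma$ lie in $L^2$. Points have zero capacity, so $C_c^\infty(M\setminus\Sigma)$ is dense in $W$. Set
\[
D:=\frac{X+iY}{\sqrt2},\qquad E:=\frac{X-iY}{\sqrt2},\qquad \Delta:=-X^2-Y^2 .
\]
Since $[X,Y]=ib$, as differential operators we have
\begin{equation}\label{eq:comm}
D^*=-E,\qquad -ED=\tfrac12(\Delta+b),\qquad -DE=\tfrac12(\Delta-b).
\end{equation}
By density,
\begin{equation}\label{eq:bochner}
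\|Du\|^2=\|Eu\|^2+b\|u\|^2\qquad\text{for all }u\in W.
\end{equation}
Thus $D$ and $E$ are closed operators with domain $W$, and $D$ is injective with closed range.

\begin{definition}
The space of \emph{holomorphic wave functions} is $\cQ:=(DW)^\perp\subseteq L^2$. We write $P$ for the orthogonal projection onto $\cQ$. We define $Z\colon L^2\to L^2$ by $Z(Du)=Eu$ for $u\in W$ and $Z=0$ on $\cQ$. By \eqref{eq:bochner}, $\|Z\|\le1$.
\end{definition}

A section $m\in L^2$ lies in $\cQ$ if and only if $Em=0$ on $M\setminus\Sigma$. This says that $m\omega$ is a square-integrable holomorphic $L$-valued $1$-form, and such forms extend over $\Sigma$. Riemann--Roch gives $\dim\cQ=r$. In a radial frame and polar coordinates at a cone point of angle $2\pi k$,
\begin{equation}\label{eq:laurent}
m=e^{-b\varrho^2/4}\sum_{\alpha\in k^{-1}\Z,\ \alpha>-1}c_\alpha\varrho^\alpha e^{i\alpha\vartheta}.
\end{equation}
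Throughout, $\varrho$ denotes the distance to $\Sigma$.

\begin{lemma}\label{lem:gap}
There is $c_0\in(0,1)$, depending only on the stratum, such that $\|Z^*m\|\geq c_0\sigma^2\|m\|$ for all $m\in\cQ$.
\end{lemma}

\begin{proof}
The constants $c,C>0$ in this proof depend only on the stratum. Let $\rho=\min(\sigma/5,b^{-1/2})$. The discs of radius $2\rho$ around the points of $\Sigma$ are disjoint embedded cones. The terms of \eqref{eq:laurent} are orthogonal on circles and satisfy $2\alpha+2\geq2/k$. Hence the integral of $|m|^2$ over $\{\varrho<\rho\}$ is at most $C$ times its integral over $\{\rho<\varrho<2\rho\}$.

Choose a smooth function $0\le\psi\le1$, equal to $0$ on $\{\varrho\le\rho/2\}$ and to $1$ on $\{\varrho\geq\rho\}$, whose $j$-th derivatives are at most $C\rho^{-j}$ for $j=1,2$. Put $w=\psi m$ and $u=Dw$. Since $m\perp DW$ and $ED=DE-b$,
\[
|\langle m,Eu\rangle|=b\int\psi|m|^2\,\eta\geq cb\|m\|^2 .
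\]
Repeated use of \eqref{eq:comm} and \eqref{eq:bochner} gives
\[
\|Du\|^2=\|E^2w\|^2+4b\|Ew\|^2+2b^2\|w\|^2 .
\]
As $Em=0$, only derivatives of $\psi$ appear on the right, and so $\|Du\|\le C\rho^{-2}\|m\|$. Finally $\langle m,Eu\rangle=\langle Z^*m,Du\rangle$. Therefore $\|Z^*m\|\geq cb\rho^2\|m\|$, and $b\rho^2\geq\sigma^2/25$.
\end{proof}

\section{The Hodge bundle}\label{sec:hodge}

We now construct the substitute for cohomology. The idea is to record, along with an $L$-valued $1$-form, a section that compensates for the curvature.

\subsection{Closed and exact triples.}
A \emph{triple} is an element $\ba=(p,q,v)$ of $(L^2)^3$. We regard $(p,q)$ as the $L$-valued $1$-form with values $p$ and $q$ on the vertical and horizontal unit vectors. Put $a^\pm=(p\pm iq)/\sqrt2$ and
\begin{align*}
|\ba|^2&:=\|p\|^2+\|q\|^2+b\|v\|^2=\|a^+\|^2+\|a^-\|^2+b\|v\|^2,\\
[\ba,\ba']&:=-i\langle p,q'\rangle+i\langle q,p'\rangle-b\langle v,v'\rangle
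=\langle a^+,a'^+\rangle-\langle a^-,a'^-\rangle-b\langle v,v'\rangle .
\end{align*}

\begin{definition}
The triples $\bd u:=(Xu,Yu,u)$ with $u\in W$ are called \emph{exact}. A triple $\ba$ is \emph{closed} if $[\ba,\bd u]=0$ for all $u\in W$. By \eqref{eq:bochner}, exact triples are closed. We let $\cH$ be the space of closed triples modulo exact ones. It inherits the form $[\cdot,\cdot]$. The \emph{Hodge norm} $\|\zeta\|$ of a class is the least value of $|\ba|$ among its representatives.
\end{definition}

Let $\cN$ be the orthogonal complement of $\{(Eu,u):u\in W\}$ in the space of pairs $(a^-,v)$, with norm $(\|a^-\|^2+b\|v\|^2)^{1/2}$. A triple is closed and orthogonal to all exact triples if and only if $a^+\in\cQ$ and $(a^-,v)\in\cN$. These are the representatives of least norm, and we call them \emph{harmonic}. Thus $\cH=\cQ\oplus\cN$. Writing $\zeta=(\zeta^+,\zeta^-)$, we have
\begin{equation}\label{eq:decomp}
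\|\zeta\|^2=\|\zeta^+\|^2+\|\zeta^-\|^2,\qquad[\zeta,\zeta]=\|\zeta^+\|^2-\|\zeta^-\|^2,\qquad\zeta^+=Pa^+,
\end{equation}
where $\ba$ is any representative. In particular the form is non-degenerate of signature $(r,\infty)$, and subspaces on which it is non-negative have dimension at most $r$.

\subsection{Teichm\"uller discs.}
The space $\cH$ and the form $[\cdot,\cdot]$ are the same for all points of an $\SL$-orbit, and only the norm changes. The norm $\|\zeta\|_t$ at $g_tS$ is obtained by minimizing
\begin{equation}\label{eq:normt}
e^{2t}\|p\|^2+e^{-2t}\|q\|^2+b\|v\|^2 .
\end{equation}
For complex $|\tau|<1$, let $S_\tau$ be the point of the orbit at which $D$ and $a^+$ become
\[
\frac{D+\tau E}{\sqrt{1-|\tau|^2}}\qquad\text{and}\qquad\frac{a^++\tau a^-}{\sqrt{1-|\tau|^2}} .
\]
These points parametrize the orbit modulo rotations, and $S_{\tanh t}=g_tS$. We write $P_\tau$ and $\zeta^+_\tau$ for the objects attached to $S_\tau$. Let $\cL:=(1-|\tau|^2)^2\partial_\tau\partial_{\bar\tau}$ be the hyperbolic Laplacian.

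\begin{definition}
The \emph{second fundamental form} $B\colon\cQ\to\cN$ sends $m$ to the orthogonal projection of $(m,0)$ onto $\cN$.
\end{definition}

Using \eqref{eq:bochner} to compute the projection, we find
\begin{equation}\label{eq:B}
Bm=(m-Eu,-u),\qquad\text{where }u\in W\text{ is defined by }Du=Z^*m.
\end{equation}
Consequently $B^*B=1-PZZ^*$ on $\cQ$, and $B^*(a^-,v)=Pa^-$. Lemma \ref{lem:gap} gives
\begin{equation}\label{eq:Bgap}
\|B\|\le1-\tfrac12c_0^2\sigma^4 .
\end{equation}

Suppose $V\subseteq\cH$ is a subspace with basis $(\zeta_i)$ on which $\zeta\mapsto\zeta_\tau^+$ is injective for all $\tau$. This holds if $V$ is positive definite or isotropic. Define
\[
F_V(\tau):=\tfrac12\log\det\langle\zeta^+_{i,\tau},\zeta^+_{j,\tau}\rangle .
\]
A change of basis changes $F_V$ by a constant. Let $V^+\subseteq\cQ$ and $V^-\subseteq\cN$ be the projections of $V$. Let $\Pi^+$ and $\Pi^-$ be the orthogonal projections onto their orthogonal complements in $\cQ$ and $\cN$.

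\begin{lemma}\label{lem:var}
The following variational formulas hold, the last two at $\tau=0$.
\begin{enumerate}
\item For $\zeta\neq0$ we have $\frac d{dt}\log\|\zeta\|_t\le\|B(g_tS)\|$.
\item If $\dim V=r$, then $2\cL F_V=\|B\|_{\HS}^2$.
\item If $V$ is isotropic, then $2\cL F_V=\|B\|_{\HS}^2-\|\Pi^-B\Pi^+\|_{\HS}^2$. Moreover the first and second derivatives of $F_V$ are bounded in terms of $r$ alone.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $(D+\tau E)W=(1+\tau Z)DW$, and $Z$ vanishes on $\cQ$. Hence every $f\in L^2$ is congruent to $P(1+\tau Z)^{-1}f$ modulo $(D+\tau E)W$. If $\zeta$ has harmonic representative $\ba$ at $\tau=0$, it follows that
\[
\zeta^+_\tau=\frac{P_\tau h(\tau)}{\sqrt{1-|\tau|^2}},\qquad h(\tau):=P(1+\tau Z)^{-1}(a^++\tau a^-).
\]
The map $h$ is holomorphic, with $h(0)=\zeta^+$ and $h'(0)=Pa^-=B^*\zeta^-$.

The range of $P_\tau$ is the range of $A:=(1+\bar\tau Z^*)^{-1}|_{\cQ}$, and $A^*$ is the identity on $\cQ$. So the compression of $P_\tau$ to $\cQ$ is
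\[
(A^*A)^{-1}=1-|\tau|^2PZZ^*+O(|\tau|^3).
\]
For two classes this gives
\begin{equation}\label{eq:expansion}
\langle\zeta^+_{1,\tau},\zeta^+_{2,\tau}\rangle=\langle h_1(\tau),h_2(\tau)\rangle+|\tau|^2\langle B\zeta_1^+,B\zeta_2^+\rangle+O(|\tau|^3).
\end{equation}
Since $\|Z\|\le1$, all the power series involved converge uniformly in $S$.

By \eqref{eq:decomp}, $\|\zeta\|_t^2=2\|\zeta^+_{\tanh t}\|^2-[\zeta,\zeta]$. Its derivative at $t=0$ is $4\operatorname{Re}\langle\zeta^-,B\zeta^+\rangle\le2\|B\|\,\|\zeta\|^2$, which proves (1).

Now choose the basis of $V$ so that the $\zeta_i^+$ are orthonormal. For holomorphic $h_i$ that are orthonormal at $0$, one has $\partial\bar\partial\log\det\langle h_i,h_j\rangle=\sum_i\|\Pi^+h_i'(0)\|^2$ at $0$. Thus \eqref{eq:expansion} yields
\[
2\cL F_V=\sum_i\|B\zeta_i^+\|^2+\sum_i\|\Pi^+B^*\zeta_i^-\|^2 .
\]
If $\dim V=r$, then $\Pi^+=0$ and we get (2). If $V$ is isotropic, the $\zeta_i^-$ are orthonormal too. The two sums are then $\|B(1-\Pi^+)\|_{\HS}^2$ and $\|(1-\Pi^-)B\Pi^+\|^2_{\HS}$, and the Taylor coefficients of the $h_i$ are uniformly bounded. This proves (3).
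\end{proof}

\paragraph*{\bf Green's formula} Let $\nu$ be an $\SL$-invariant probability measure. Suppose that for each $S$ we are given a smooth function $F_S$ on the disc with $\cL F_S(\tau)=\varphi(S_\tau)$, where $\varphi\in L^1(\nu)$ is rotation invariant. Then
\begin{equation}\label{eq:green}
\int\bigg(\frac1{2\pi}\int_0^{2\pi}F_S(e^{i\theta}\tanh t)\,d\theta-F_S(0)\bigg)d\nu=2\log\cosh t\int\varphi\,d\nu .
\end{equation}
Indeed, the inner difference is the integral of $\cL F_S$ against a positive measure on the disc. The mass of this measure is $2\log\cosh t$, as one sees by testing with $-\log(1-|\tau|^2)$.

\section{Ergodic integrals}\label{sec:erg}

We now attach to each observable a single class in $\cH$, and show that its Hodge norm at time $t$ measures the ergodic integrals of length $e^t$.

\subsection{The class of an observable.}
For $f\in\cF$ the triple $(f,0,ib^{-1}Yf)$ is closed, because its pairing with $\bd u$ is $-i\langle f,Yu\rangle-i\langle Yf,u\rangle=0$. Let $\zeta_f$ be its class. By \eqref{eq:decomp},
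\begin{equation}\label{eq:zetaf}
\|\zeta_f\|_t^2=e^{2t}\|P_{\tanh t}f\|^2+b^{-1}\|Yf\|^2 .
\end{equation}

\begin{proposition}\label{prop:compare}
Let $f\in\cF$ and $T=e^t$.
\begin{enumerate}
\item There is $u\in W$ with $T\|f-Xu\|\le\|\zeta_f\|_t$ and $\|u\|\le\|\zeta_f\|_t$. In particular, $\|I_{T'}f\|\le3\|\zeta_f\|_t$ for all $T'\le T$.
\item There is a finite measurable function $\Gamma$ on $\cP_N$ such that
\[
\|\zeta_f\|_t\le\Gamma(g_tS)\Dev_T(f)+\|Yf\| .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Choose $u$ so that $(f,0,ib^{-1}Yf)-\bd u$ is harmonic at $g_tS$. By \eqref{eq:normt}, both $T\|f-Xu\|$ and $\sqrt b\,\|ib^{-1}Yf-u\|$ are at most $\|\zeta_f\|_t$. Together with \eqref{eq:zetaf} this gives $\|u\|\le2b^{-1/2}\|\zeta_f\|_t$, and $b>4$. The last claim follows from $I_{T'}f=I_{T'}(f-Xu)+U_{T'}u-u$.

(2) By \eqref{eq:laurent}, every $m\in\cQ$ has $Xm\in L^1$ and $m/\varrho\in L^1$. Let $\Gamma(S)$ be the maximum of $\|m\|_{L^1}+\|Xm\|_{L^1}$ over unit vectors $m\in\cQ$. The section $w=T^{-1}\int_0^TI_{T'}f\,dT'$ is bounded by $\Dev_T(f)$ and satisfies
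\[
Tf=I_Tf-(e^tX)w .
\]
Pair this identity with a unit holomorphic wave function $m$ of $g_tS$ and integrate by parts. There is no contribution from $\Sigma$, since $m/\varrho\in L^1$. We get $T|\langle f,m\rangle|\le\Gamma(g_tS)\Dev_T(f)$, and \eqref{eq:zetaf} concludes.
\end{proof}

\subsection{Pointwise bounds.}
Call a translation surface \emph{tempered} if the averages $t^{-1}\int_0^t\sigma(g_sS)^4\,ds$ converge to a positive limit. Since $\log\sigma(g_tS)$ is $1$-Lipschitz in $t$, this forces $\sigma(g_tS)=e^{-o(t)}$. Almost every surface is tempered for any $\SL$-invariant probability measure.

Chaika and Eskin \cite[Theorem 1.1]{CE} proved that, for every surface, the Teichm\"uller geodesic in almost every direction equidistributes for the affine probability measure on the orbit closure. So almost every rotation of any given surface is tempered, with a limit that does not depend on the angle.

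\begin{proposition}\label{prop:sup}
Let $(M,\omega)$ be tempered and $0\le\gamma<\gamma'\le1$. There is $C>0$, independent of the bundle and of its degree, with the following property. If $f\in\cF$ satisfies $\sup_{T'\le T}\|I_{T'}f\|\le KT^\gamma$ for all $T\geq1$, then
\[
\Dev_T(f)\le C\big(\sqrt b\,K+\|f\|_{\cF}\big)T^{\gamma'}\qquad\text{for all }T\geq1 .
\]
\end{proposition}

\begin{proof}
Fix $T=e^t\geq1$ and put
\[
\sigma=\sigma(g_tS),\qquad\epsilon=(\sigma/88)^{1/\gamma'},\qquad\epsilon'=\sigma/(88b).
\]
Cut a regular vertical segment of length at most $T$ into at most $11/\sigma$ pieces of length at most $\sigma T/10$. Let $J$ be a piece and $l$ its length. On $g_tS$ it has length at most $\sigma/10$, and there is no saddle connection or closed geodesic shorter than $\sigma$. Therefore, on at least one of its two sides, $J$ bounds an embedded rectangle free of cone points whose width on $S$ is $\epsilon'/T$.

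On this rectangle use a frame that is parallel along $J$ and along horizontal segments. With $J$ at $x=0$ we have $Y=\partial_x$ and $X=\partial_y-ibx$. Suppose $l>\epsilon T$ and set $T'=l-\epsilon T$. For a point $(x,s)$ of the rectangle with $0\le s\le\epsilon T$,
\[
|I_{T'}f(x,s)|=\bigg|\int_s^{s+T'}e^{-ibx(y-s)}f(x,y)\,dy\bigg| .
\]
We change this integral into $\int_Jf$ in three steps. Replacing $f(x,y)$ by $f(0,y)$ costs at most $\|Yf\|$, by Cauchy--Schwarz on the rectangle. Removing the exponential then costs at most $2b\epsilon'\Dev_T(f)$, by integration by parts. Extending the integral to all of $J$ costs at most $2\Dev_{\epsilon T}(f)$.

The points $(x,s)$ fill a set of area $\epsilon\epsilon'$. Averaging over them,
\[
\bigg|\int_Jf\bigg|\le(\epsilon\epsilon')^{-1/2}KT^\gamma+\|Yf\|+2b\epsilon'\Dev_T(f)+2\Dev_{\epsilon T}(f).
\]
This holds trivially when $l\le\epsilon T$. Now sum over the pieces. Since $\sigma^{-1}=T^{o(1)}$, we obtain
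\[
\Dev_T(f)\le C\big(\sqrt b\,K+\|Yf\|\big)T^{\gamma'}+\tfrac14\Dev_T(f)+\tfrac14\epsilon^{-\gamma'}\Dev_{\epsilon T}(f).
\]
For $T\le1$ we have $\Dev_T(f)\le\|f\|_{L^\infty}T^{\gamma'}$. The supremum of $T^{-\gamma'}\Dev_T(f)$ over $0<T\le T_0$ is finite, and so it is at most $2C(\sqrt b\,K+\|f\|_{\cF})$ for every $T_0$, provided $C\geq1$.
\end{proof}

\begin{proposition}\label{prop:sqrt}
The conclusion of Theorem \ref{thm:every}(2) holds for the vertical direction of every tempered surface.
\end{proposition}

\begin{proof}
Let $I^c_T$ denote integration along $\Phi^c$. If $F$ has zero fiber averages, Plancherel's theorem in each Fourier mode gives $\int_\R\|I^c_TF\|^2\,dc\le T\|F\|^2$. As $\dim C=3$, the inclusion of the Sobolev space $H^2(C)$ into $L^2(\mu)$ is Hilbert--Schmidt. Sum over an orthonormal basis of the subspace of $H^2(C)$ with zero fiber averages. We find that for almost every $c$,
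\[
\sum_{j\geq1}j^{-2}2^{-j}\|I^c_{2^j}\|^2_{\HS}<\infty .
\]
For such $c$, binary expansion gives $\sup_{T'\le T}\|I^c_{T'}F\|\le K_\epsilon\|F\|_{H^2}T^{1/2+\epsilon}$. Apply this bound and Proposition \ref{prop:sup} to each Fourier component of a smooth $F$. Their norms decay faster than any power of $|n|$, so the resulting estimates can be summed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:every}]
Rotate the given direction to the vertical. We may assume that the surface is tempered, with a limit that does not depend on the direction. Part (2) is Proposition \ref{prop:sqrt}.

By Lemma \ref{lem:var}(1) and \eqref{eq:Bgap}, there are $\delta>0$, independent of the direction, and $K>0$ such that
\[
\|\zeta_f\|_t\le K\|f\|_{\cF}\,e^{(1-2\delta)t}\qquad\text{for all }t\geq0 .
\]
This holds for every Heisenberg line bundle of every degree. Propositions \ref{prop:compare}(1) and \ref{prop:sup} then give, for $n\neq0$ and uniformly in $c$,
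\[
\Dev^c_T(F_n)\le K'|n|^{1/2}\|F_n\|_{\cF}\,T^{1-\delta}.
\]
The Dirichlet integral is conformally invariant, so $\|F_n\|_{\cF}\le K''n^{-2}\|F\|_{C^3}$. Hence these bounds are summable in $n$.

It remains to treat $F_0$, a function on $M$ with square-integrable first derivatives. Athreya and Forni \cite{AF} proved that there is $\delta_0>0$ such that, on every surface of the stratum and in almost every direction, the ergodic integrals of such a function of mean zero are $O(\|F_0\|_{H^1}T^{1-\delta_0})$, uniformly over points with infinite forward orbit; see also \cite[\S2.3]{F23}. Replacing $\delta$ by $\min(\delta,\delta_0)$ proves (1).
\end{proof}

\section{Lyapunov exponents}\label{sec:lyap}

We now show that the cocycle has exactly $r$ positive exponents, and deduce Theorem \ref{thm:dev}. Throughout, $\nu$ is an ergodic $\SL$-invariant probability measure on $\cP_N$. By Mautner's phenomenon it is ergodic for $g_1$.

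\subsection{The multiplicative ergodic theorem.}
Let $J_t$ be the involution of $\cH$ equal to $1$ on $\cQ(g_tS)$ and to $-1$ on $\cN(g_tS)$. Then $\|\zeta\|_t^2=\langle G_t\zeta,\zeta\rangle_0$ with $G_t=J_0J_t$. The operator $G_t-1$ has rank at most $2r$, and $J_0G_tJ_0=G_t^{-1}$. So the eigenvalues of $G_t$ are $1$ and $e^{\pm2\ell_i(t)}$, where
\[
t\geq\ell_1(t)\geq\dots\geq\ell_r(t)\geq0 .
\]
The compression of $G_t$ to $\cQ(S)$ is the restriction of $(G_t+G_t^{-1})/2$, and its eigenvalues are the numbers $\cosh2\ell_i(t)$. Taking $V=\cQ(S)$ with an orthonormal basis, we get from \eqref{eq:decomp}
\begin{equation}\label{eq:FQ}
F_V(\tanh t)=\sum_i\log\cosh\ell_i(t).
\end{equation}

We use the theorem of Karlsson and Margulis \cite[Theorem 2.1 and \S7]{KM}, applied to the non-positively curved space of positive operators $G$ with $G-1$ Hilbert--Schmidt. It says the following. Let $A_n$ be a measurable cocycle of invertible operators on a separable Hilbert space, over an ergodic transformation, with $\|\log A_1^*A_1\|_{\HS}$ integrable. Then almost surely there is a self-adjoint Hilbert--Schmidt operator $\Lambda$ with $\|\log(e^{-n\Lambda}A_n^*A_ne^{-n\Lambda})\|_{\HS}=o(n)$.

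After a measurable unitary trivialization of the spaces $\cH$, this applies with $A_n^*A_n=G_n$. Thus, for almost every $S$ and uniformly in $\zeta\in\cH$,
\[
\|\zeta\|_t=e^{o(t)}\|e^{t\Lambda}\zeta\|_0 .
\]
By the min--max principle the limits $\lambda_i:=\lim\ell_i(t)/t$ exist, and the non-zero eigenvalues of $\Lambda$ are the non-zero numbers $\pm\lambda_i$. By ergodicity the $\lambda_i$ are constant. Every non-zero class has an \emph{exponent} $\lim t^{-1}\log\|\zeta\|_t$. Lemma \ref{lem:var}(1) and \eqref{eq:Bgap} show that $\lambda_1<1$.

\begin{proposition}\label{prop:KZ}
We have $\lambda_1+\dots+\lambda_r=\int\|B\|_{\HS}^2\,d\nu$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:var}(2), \eqref{eq:green}, \eqref{eq:FQ}, and the rotation invariance of $\nu$,
\[
\int\sum_i\log\cosh\ell_i(t)\,d\nu=\log\cosh t\int\|B\|^2_{\HS}\,d\nu .
\]
Divide by $t$ and use dominated convergence.
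\end{proof}

\subsection{Positivity.}
Let $\cH^s$ be the space of classes that decay exponentially as $t\to+\infty$. Its dimension $k$ is the number of positive exponents. It is isotropic, because
\begin{equation}\label{eq:pairing}
|[\zeta,\zeta']|\le\|\zeta\|_t\|\zeta'\|_t\qquad\text{for all }t.
\end{equation}
The distributions $p-Xv$ and $q-Yv$ on $M\setminus\Sigma$ depend only on the class of $(p,q,v)$. If both vanish, then $v\in W$ and the class is zero. If the class is in $\cH^s$, then by \eqref{eq:normt} it has representatives whose components $p$ and $v$ tend to zero in $L^2$. Hence
\begin{equation}\label{eq:stable}
p=Xv\qquad\text{for every representative of a class in }\cH^s .
\end{equation}

\begin{proposition}\label{prop:positive}
We have $\lambda_r>0$.
\end{proposition}

\begin{proof}
Let $V=\cH^s(S)$. This subspace does not change when $S$ is moved by the lower triangular subgroup, since the corresponding norms stay comparable as $t\to+\infty$. That subgroup acts transitively on the Teichm\"uller disc. Let $\partial_t$ and $\partial_s$ denote differentiation along $g_t$ and along the lower triangular unipotent flow. In these horocyclic coordinates,
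\[
\cL=\tfrac14\partial_t^2-\tfrac12\partial_t+\partial_s^2 .
\]

The derivatives $\partial_tF_V$ and $\partial_sF_V$ are well defined measurable functions of $S$. By Lemma \ref{lem:var}(3) they are bounded and have bounded derivatives along the two flows. So $\partial_t^2F_V$ and $\partial_s^2F_V$ have integral zero. As $V$ is isotropic, $F_V$ is, up to a constant, the logarithm of the Hodge volume of a basis of $V$. Birkhoff's theorem then gives $\int\partial_tF_V\,d\nu=-\sum_{i\le k}\lambda_i$. Therefore
\[
\sum_{i\le k}\lambda_i=2\int\cL F_V\,d\nu=\int\big(\|B\|^2_{\HS}-\|\Pi^-B\Pi^+\|^2_{\HS}\big)\,d\nu .
\]
The left side is the sum of all the $\lambda_i$. By Proposition \ref{prop:KZ}, $\Pi^-B\Pi^+=0$ almost everywhere.

Suppose that $k<r$. Then there is a non-zero $m\in\cQ$ orthogonal to $V^+$, and it satisfies $Bm\in V^-$. In other words, $(m',Bm)\in\cH^s$ for some $m'\in\cQ$. Let $u$ be as in \eqref{eq:B}. Adding $\bd u$ to the harmonic representative of this class gives a representative with
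\[
a^+=m'+Du,\qquad a^-=m,\qquad v=0 .
\]
By \eqref{eq:stable} it has $p=0$, that is, $Du=-m-m'$. But $DW\perp\cQ$, so $Z^*m=Du=0$. This contradicts Lemma \ref{lem:gap}.
\end{proof}

\subsection{Invariant distributions.}
Choose a basis $e_1,\dots,e_r$ of $\cH^s$ consisting of eigenvectors of $\Lambda$, where $e_i$ has exponent $-\lambda_i$. Define
\[
\cD_i(f):=[\zeta_f,e_i].
\]

\begin{proof}[Proof of Theorem \ref{thm:dev}]
If $(p,q,v)$ represents $e\in\cH^s$, then
\[
[\zeta_f,e]=-i\langle f,q\rangle-i\langle Yf,v\rangle ,
\]
which is continuous on $\cF$. If it vanishes for all $f\in C_c^\infty(M\setminus\Sigma)$, then $q=Yv$, and $e=0$ by \eqref{eq:stable}. So the $\cD_i$ are linearly independent as distributions. Their invariance will follow from (2).

Let $\lambda>0$. By \eqref{eq:pairing}, classes of exponent less than $\lambda$ pair to zero with every $e_i$ such that $\lambda_i\geq\lambda$. Both conditions define subspaces of codimension $\#\{i:\lambda_i\geq\lambda\}$, so they are equivalent. Hence $\zeta_f$ has exponent $\lambda_i$ under the hypothesis of (1), and it grows subexponentially if all $\cD_j(f)$ vanish. Propositions \ref{prop:compare}(1) and \ref{prop:sup} now give the upper bounds on $\Dev_T(f)$ in (1) and (2).

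For the lower bound in (1), Birkhoff's theorem provides times $t_j\to\infty$ with $t_{j+1}/t_j\to1$ along which $\Gamma(g_{t_j}S)$ is bounded. Apply Proposition \ref{prop:compare}(2) at these times, and use that $\Dev_T(f)$ is non-decreasing in $T$.

If $f=Xu$ with $u\in L^2$, then $\|I_Tf\|$ is bounded. Proposition \ref{prop:sup} gives $\Dev_T(f)=O(T^\epsilon)$ for all $\epsilon>0$. By (1), all the $\cD_i(f)$ vanish.

For the converse, let $\cH^u$ be the space of classes that decay exponentially as $t\to-\infty$. Rotating by $\pi/2$ shows that it is isotropic of dimension $r$ and that its representatives satisfy $q=Yv$. So $\cH^u\cap\cH^s=0$. As there is no isotropic subspace of dimension $r+1$, the form pairs $\cH^u$ and $\cH^s$ perfectly. Let $\cH^c$ be the complement of $\cH^u\oplus\cH^s$ orthogonal for $[\cdot,\cdot]$. The classes that pair to zero with $\cH^s$ are those of $\cH^s\oplus\cH^c$.

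The space $\cH^u\oplus\cH^s$ contains a positive definite subspace of dimension $r$, which is the graph of a strict contraction $\cQ\to\cN$. Then $\cH^c$ lies in the graph of the adjoint contraction. Consequently there is a finite measurable function $K(S)$ with
\[
\|\zeta\|^2\le-K(S)[\zeta,\zeta]\qquad\text{for all }\zeta\in\cH^c .
\]
The space $\cH^c$ and the form are constant along the orbit $g_tS$. By Poincar\'e recurrence, every class in $\cH^s\oplus\cH^c$ is therefore bounded along a sequence of times tending to infinity.

If all $\cD_i(f)$ vanish, this applies to $\zeta_f$. Proposition \ref{prop:compare}(1) then gives a sequence $u_j$, bounded in $L^2$, with $Xu_j\to f$. Any weak limit solves $Xu=f$.
\end{proof}

\begin{question}
Does Theorem \ref{thm:dev} hold on every translation surface, for every bundle and almost every direction?
\end{question}

\section{The sum of the exponents}\label{sec:sum}

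We now evaluate the integral in Proposition \ref{prop:KZ}, assuming that $\nu$ is invariant under twists. We show that $\|B\|_{\HS}^2$ equals the Laplacian of a determinant, up to terms that become local as a spectral parameter tends to infinity.

\subsection{A determinant.}
The operator $\square:=D^*D=E^*E+b$ is the Friedrichs extension of $\frac12(\Delta+b)$. Its eigenvalues satisfy $\mu_j\geq b$ and $\sum\mu_j^{-2}<\infty$. Write $R_a=(\square+a)^{-1}$. For $z>2b$ set
\[
R'_z:=(DD^*+z)^{-1},\qquad R''_z:=(EE^*-b+z)^{-1},
\]
where the adjoints are those of the closed operators with domain $W$.

By \eqref{eq:comm}, the range of $R'_z-R''_z$ consists of $L^2$ solutions of $(\frac12(\Delta-b)+z)u=0$ on $M\setminus\Sigma$. Separate variables near $\Sigma$. Such a solution lies in $W$, and hence is zero, once its coefficients of $\log\varrho$ and of $\varrho^{-|\alpha|}e^{i\alpha\vartheta}$, $0<|\alpha|<1$, vanish at every cone point. Thus
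\begin{equation}\label{eq:rank}
\operatorname{rank}(R'_z-R''_z)\le\sum_{o\in\Sigma}(2k_o-1).
\end{equation}
Define
\begin{align*}
\Psi_z(S)&:=\sum_j\log\Big(1-\frac{z^2}{(\mu_j+z)^2}\Big),\\
\Xs(z)&:=z\tr\big((R'_z-R''_z)ER_zE^*\big),\\
\Xr(z)&:=z(z-b)\tr(R_{z-2b}R_z).
\end{align*}
Put $\Xi(z):=\Xs(z)-\Xr(z)$ for $z>2b$, and $\Xi(0):=r-\|B\|_{\HS}^2$.

\begin{lemma}\label{lem:det}
The function $\tau\mapsto\Psi_z(S_\tau)$ is smooth, and at $\tau=0$ we have $\cL\Psi_z=\Xi(0)-2\Xi(z)+\Xi(2z)$.
\end{lemma}

\begin{proof}
Regard $\square+a$ as an isomorphism from $W$ to its antidual $W^*$. It depends real analytically on $\tau$, with
\[
\square_\tau=\square+\tau D^*E+\bar\tau E^*D+|\tau|^2(E^*E+\square)+O(|\tau|^3).
\]
The inclusion $W\to W^*$ is Hilbert--Schmidt. So $\Psi_z=\log\det(1-z^2R_z^2)$ is the logarithm of a Fredholm determinant, and it is smooth.

Let $a$ run over $0,z,2z$, with weights $c_a=1,-2,1$. The operator $\sum c_aR_a=2z^2R_0R_zR_{2z}$ is a smooth function of $\tau$ with values in the trace class operators from $W^*$ to $W$. Differentiating the determinant gives $\partial_{\bar\tau}\Psi_z=\tr(\partial_{\bar\tau}\square\cdot\sum c_aR_a)$. Differentiate once more, and use $\square R_a=1-aR_a$ and $\sum c_a=0$:
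\[
\cL\Psi_z=\tr\sum_ac_a\big(E^*(1-DR_aD^*)ER_a-aR_a\big).
\]

We check that each of the three terms is of trace class, with trace $\Xi(a)$. For $a=0$ we have $1-DR_0D^*=P$ and $ER_0E^*=ZZ^*$. The trace is $\tr(PZZ^*P)=r-\|B\|^2_{\HS}$. For $a>2b$ we have $1-DR_aD^*=aR'_a$ and $E^*R''_aE=1-(a-b)R_{a-2b}$. So the term equals
\[
aE^*(R'_a-R''_a)ER_a-a(a-b)R_{a-2b}R_a .\qedhere
\]
\end{proof}

\subsection{The cone points.}

\begin{lemma}\label{lem:cone}
The function $\Xs(z)$ is bounded uniformly in $S$ and $z>2b$. For every $S$ it tends to $g-1-2\kappa$ as $z\to\infty$.
\end{lemma}

\begin{proof}
The operator $ER_zE^*=1-(z+b)(EE^*+z+b)^{-1}$ is a contraction, and $\|z(R'_z-R''_z)\|\le2$. Boundedness follows from \eqref{eq:rank}.

For a closed operator $A$ write $\cR(A)=z(AA^*+z)^{-1}$. Up to errors $O(1/z)$ in norm, we have $z(R'_z-R''_z)=\cR(D)-\cR(E)$ and $ER_zE^*=1-\cR(E)$.

\emph{Localization.} Choose smooth functions $\psi_j$ with $\sum\psi_j^2=1$, locally constant near $\Sigma$, each supported in an embedded flat disc or cone. Let $D_j$ and $E_j$ be the Cauchy--Riemann operators of the trivial connection on the corresponding plane or infinite cone. In a radial frame they differ from $D$ and $E$, on the support of $\psi_j$, by bounded multiplication operators.

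Consider the self-adjoint operator $\mathbb D=\left(\begin{smallmatrix}0&D^*\\D&0\end{smallmatrix}\right)$ and its analogue $\mathbb D_j$. Multiplication by $\psi_j$ maps the domain of $\mathbb D_j$ into that of $\mathbb D$, and $\mathbb D\psi_j-\psi_j\mathbb D_j$ is bounded. Hence
\[
(\mathbb D\pm i\sqrt z)^{-1}\psi_j-\psi_j(\mathbb D_j\pm i\sqrt z)^{-1}=O(1/z).
\]
Subtracting the two signs gives $\cR(D)\psi_j=\psi_j\cR(D_j)+O(z^{-1/2})$. The same holds for $E$. Thus, in norm,
\[
z(R'_z-R''_z)=\sum_j\psi_j\big(\cR(D_j)-\cR(E_j)\big)\psi_j+o(1).
\]
On the plane $\cR(D_j)=\cR(E_j)$, and on a cone the difference has finite rank, as computed below. So the error has bounded rank and is $o(1)$ in trace norm.

On each cone, apply the dilation that normalizes $z$ to $1/2$. The dilated cutoff tends strongly to $1$. It follows that $\Xs(z)$ converges to the sum over the cone points of
\begin{equation}\label{eq:conetrace}
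\tr\big((\cR(D_j)-\cR(E_j))(1-\cR(E_j))\big)\big|_{z=1/2}.
\end{equation}

\emph{The infinite cone.} Let its angle be $2\pi k$. The operators $2D_jD_j^*$ and $2E_jE_j^*$ are rotation invariant self-adjoint extensions of $\Delta$. On the angular modes $e^{i\alpha\vartheta}$ with $|\alpha|\geq1$ the extension is unique. For $\alpha=0$ both exclude $\log\varrho$. So the two agree on these modes.

Let $0<|\alpha|<1$. A function $u$ in the domain of $D_jD_j^*$ has $\bar\partial u$ of finite energy. This allows the leading behavior $\varrho^\alpha e^{i\alpha\vartheta}$, which is holomorphic, and excludes $\varrho^{-\alpha}e^{i\alpha\vartheta}$. For $E_jE_j^*$ the roles are reversed. So on this mode $\cR(D_j)=\mathsf G_\alpha$ and $\cR(E_j)=\mathsf G_{-\alpha}$. Here $\mathsf G_\alpha$ has kernel $\mathsf I_\alpha(\min(\varrho,\varrho'))\,\mathsf K_\alpha(\max(\varrho,\varrho'))$ with respect to $\varrho\,d\varrho$, in terms of the modified Bessel functions. The classical identities
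\[
\mathsf I_{-\alpha}-\mathsf I_\alpha=\frac{2\sin\pi\alpha}{\pi}\,\mathsf K_\alpha,\qquad\int_0^\infty\mathsf K_\alpha(\varrho)^2\varrho\,d\varrho=\frac{\pi\alpha}{2\sin\pi\alpha}
\]
show that $\mathsf G_{-\alpha}-\mathsf G_\alpha$ is $\alpha$ times an orthogonal projection of rank one. The modes $\alpha$ and $-\alpha$ together contribute $\tr(\mathsf G_{-\alpha}-\mathsf G_\alpha)^2=\alpha^2$ to \eqref{eq:conetrace}. Hence \eqref{eq:conetrace} equals
\[
\sum_{n=1}^{k-1}\frac{n^2}{k^2}=\frac{k-1}2-\frac16\Big(k-\frac1k\Big).
\]
Since $\sum_o(k_o-1)=2g-2$, the sum over the cone points is $g-1-2\kappa$.
\end{proof}

\subsection{The heat trace.}
Let $\Theta(s):=\tr e^{-s\Delta/2}$, where $\Delta$ is the Friedrichs extension. The next lemma is the only point in the computation of the sum that uses twists. Averaging over them removes the closed geodesics, which in \cite{EKZ} give rise to a Siegel--Veech constant.

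\begin{lemma}\label{lem:heat}
The function $\int\Theta(s)\,d\nu-\frac1{2\pi s}$ is bounded on $(0,\infty)$ and tends to $-\kappa$ as $s\to0$.
\end{lemma}

\begin{proof}
Let $\overline\Theta(s)$ be the average of $\Theta(s)$ over the compact torus which is the closure of the twist orbit of $S$. Since $\nu$ is invariant under twists, $\int\Theta\,d\nu=\int\overline\Theta\,d\nu$.

Brownian motion on $M$ avoids $\Sigma$ and is the lift of a planar Brownian motion. By the Feynman--Kac--It\^o formula, the heat kernel at $(\bx,\bx)$ is the integral of the holonomy over Brownian loops based at $\bx$. A twist multiplies the holonomy of a loop by a character of its period. So only loops of period zero survive the averaging, and
\[
\overline\Theta(s)=\frac1{2\pi s}\int_M\mathbb E\big[H_{\bx}(\beta)\big]\,d\eta(\bx).
\]
Here $\beta$ is a planar Brownian bridge from $0$ to $0$ of duration $s$. The quantity $H_{\bx}(\beta)$ is the holonomy along the lift of $\beta$ starting at $\bx$ if that lift closes up, and is $0$ otherwise.

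Let $H(\beta)$ be the holonomy of $\beta$ for the connection of curvature $-ib\,dx\wedge dy$ on the plane. L\'evy's area formula gives $\mathbb E[H]=\frac{bs/2}{\sinh(bs/2)}$. Thus $(\mathbb E[H]-1)/s$ is bounded and tends to $0$ with $s$.

If $\max|\beta|<\varrho(\bx)$, then $H_{\bx}(\beta)=H(\beta)$. The complementary event has probability at most $4e^{-\varrho(\bx)^2/s}$. The set $\{\varrho\le a\}$ has area at most $\pi a^2\sum k_o$ for all $a>0$. Therefore
\[
\frac1{2\pi s}\int_M\mathbb E|H_{\bx}-H|\,d\eta\le4\sum_ok_o .
\]
So $\overline\Theta(s)-\frac1{2\pi s}$ is bounded uniformly in $s$ and $S$.

Now fix $S$ and let $s\to0$. Only neighborhoods of the cone points contribute to the integral of $\mathbb E[H_{\bx}-H]/s$. Dilate them by $s^{-1/2}$. The holonomies tend to $1$, and the Gaussian bound above allows dominated convergence. The contribution of a cone point tends to the integral over the infinite cone of the difference between its scalar heat kernel on the diagonal and that of the plane. For the angle $2\pi k$ this integral is $\frac1{12}(\frac1k-k)$ \cite{Ch}. Hence $\overline\Theta(s)-\frac1{2\pi s}\to-\kappa$, and we may integrate over $S$.
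\end{proof}

\subsection{Proofs and consequences.}

\begin{proof}[Proof of Theorem \ref{thm:sum}]
We have
\[
\tr(R_{z-2b}R_z)=\int_0^\infty e^{-(z-b/2)s}\,\frac{\sinh bs}b\,\Theta(s)\,ds .
\]
By Lemma \ref{lem:heat}, $\Xr(z)$ is integrable. Since $z(z-b)=(z-b/2)^2-b^2/4$ and $b=2\pi N$, as $z\to\infty$,
\[
\int\Xr(z)\,d\nu=\frac{z-b/2}{2\pi}-\kappa+o(1)=\frac z{2\pi}-\frac N2-\kappa+o(1).
\]
Together with Lemma \ref{lem:cone}, this gives
\[
\int\Xi(z)\,d\nu=-\frac z{2\pi}+g-1+\frac N2-\kappa+o(1).
\]

The function $\Psi_z$ is integrable too, because $|\Psi_z|\le C_z\tr R_z^2\le C_z\tr(R_{z-2b}R_z)$. Apply \eqref{eq:green} to $F_S(\tau)=\Psi_z(S_\tau)$. The left side vanishes by invariance of $\nu$, so $\int\cL\Psi_z\,d\nu=0$. Lemma \ref{lem:det} now gives
\[
r-\int\|B\|^2_{\HS}\,d\nu=\lim_{z\to\infty}\int\big(2\Xi(z)-\Xi(2z)\big)\,d\nu=g-1+\frac N2-\kappa .
\]
By Proposition \ref{prop:KZ}, the sum of the exponents is $N/2+\kappa$.

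By Fubini's theorem, for $\nu$-almost every $S$, Theorem \ref{thm:dev} holds for almost every twist of $S$ by a multiple of $dy$. For almost every such twist, Proposition \ref{prop:sqrt} bounds the ergodic integrals of all $f\in C_c^\infty(M\setminus\Sigma)$ by $O(T^{1/2+\epsilon})$. Choosing $f$ with $\cD_1(f)\neq0$ shows that $\lambda_1\le1/2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sharp}]
The upper bound is Proposition \ref{prop:sqrt}. For $n\geq1$, the map $L\mapsto L^n$ sends $\nu$ to an ergodic $\SL$-invariant measure on $\cP_{nN}$ which is invariant under twists. By Theorem \ref{thm:sum} its top exponent is at least
\[
\frac{nN/2+\kappa}{nN+g-1},
\]
which tends to $1/2$. For almost every $S$ and $c$, Theorem \ref{thm:dev} applies to all these powers at once. The vanishing of the leading distribution of $L^n$ on the corresponding Fourier component of $F$ defines a closed hyperplane. The deviation of $F$ is at least that of each of its components. So the lower bound holds for $F$ outside these hyperplanes.
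\end{proof}

\begin{remark}\label{rem:corr}
Let $g\geq2$. By \eqref{eq:deficit} we have $0<\lambda_r<1/2$. For almost every $S$ there is $f\in C_c^\infty(M\setminus\Sigma)$ with $\cD_1(f)=\dots=\cD_{r-1}(f)=0$ and $\cD_r(f)\neq0$. If $\langle U_tf,f\rangle=O(|t|^{-3})$, then
\[
\|I_Tf\|^2=\int_{-T}^T(T-|t|)\langle U_tf,f\rangle\,dt=aT+O(1)
\]
for some $a\geq0$. If $a>0$, then $\Dev_T(f)$ grows at least like $T^{1/2}$. If $a=0$, then $\Dev_T(f)=O(T^\epsilon)$ by Proposition \ref{prop:sup}. Both cases contradict Theorem \ref{thm:dev}. So the decay estimate of \cite[Theorem 3.7]{AAF} does not hold in higher genus.
\end{remark}

\begin{question}
Let $g\geq2$ and let $\nu$ be the extension of a Masur--Veech measure by Haar measure. Are the exponents $\lambda_1,\dots,\lambda_r$ distinct? How is the total \eqref{eq:deficit} distributed among them as $N\to\infty$?
\end{question}

\end{document}
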